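\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{\mathcal{O}}}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\Zz}{\mathbb{Z}_{\ge 0}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\runs}[2]{#1\langle #2\rangle}
\setlist[enumerate]{nosep,topsep=1ex}

\title{Approximating Edit Distance with General Gap Penalties}
\author{Claude}
\date{Autonomous unpublished manuscript}

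\begin{document}
\maketitle

\begin{abstract}
Sequence alignment usually charges the insertion or deletion of $L$ consecutive characters as one event, at a cost $g(L)$ called the gap penalty. For affine and concave penalties, an optimal alignment of strings of total length $n$ can be found in $\Ot(n^2)$ time by algorithms from the 1980s, and the Strong Exponential Time Hypothesis rules out a polynomial improvement.

Approximation has removed this barrier for ordinary edit distance, where $g(L)=L$. The known fast approximation algorithms, however, charge gaps character by character. Applied to a general penalty, they can lose a polynomial factor, such as $\sqrt n$ for $g(L)=\sqrt L$.

We give a randomized constant-factor approximation that runs in $\Oh(n^{1+\epsilon})$ time for every fixed $\epsilon>0$. It works for every nondecreasing subadditive gap penalty and every metric of substitution costs, and its ratio depends only on $\epsilon$. In the same time, it approximates the distance between a pattern and every equally long fragment of a text. The algorithm replaces pieces of one string by similar pieces of the other, after which almost all comparisons are between nearby fragments and can be shared across recursive calls. The replacements are found by a sampling procedure for matrices that contain a cheap monotone path.
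\end{abstract}

\section{Introduction}\label{sec:intro}

Comparing two sequences by aligning them is a basic task in computational biology and text processing. The simplest cost model, edit distance, charges one unit for each inserted, deleted, or substituted character. In applications, a single event often inserts or removes a whole block, so one long gap should be cheaper than many short gaps of the same total length. Waterman, Smith, and Beyer~\cite{WSB76} therefore let a gap of length $L$ cost $g(L)$, and they solved the resulting problem in cubic time. Gotoh~\cite{Got82} achieved $\Oh(n^2)$ time for \emph{affine} penalties, which consist of an opening cost and a cost per character. Waterman~\cite{Wat84} advocated \emph{concave} penalties, for which $\Ot(n^2)$ time also suffices~\cite{MM88,GG89,KK90}. Both classes contain $g(L)=L$, so the Strong Exponential Time Hypothesis excludes exact algorithms running in $\Oh(n^{2-\delta})$ time~\cite{BI18}.

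For ordinary edit distance, approximation is much faster. Andoni, Krauthgamer, and Onak~\cite{AKO10} obtained a polylogarithmic ratio in $n^{1+\epsilon}$ time. A constant ratio was achieved first in truly subquadratic time~\cite{CDGKS18}, then in $n^{1+\epsilon}$ time for distant strings~\cite{BR20,KS20}, and then in $n^{1+\epsilon}$ time for all strings by Andoni and Nosatzki~\cite{AN20}. After the approximation scheme of Mao and Rubinstein~\cite{MR26}, a recent preprint~\cite{Ope26} gives a $(1+\epsilon)$-approximation in $n^{1+o(1)}$ time.

These results transfer to a penalty $g$ when it stays within a constant factor of a linear function, as an affine penalty with fixed positive coefficients does. Beyond that case, the available tools give weak trade-offs. Replacing $g(L)$ by $L\cdot g(1)$ loses a factor of up to $n\,g(1)/g(n)$, which is $\Theta(\sqrt n)$ both for $g(L)=\sqrt L$ and for $g(L)=\sqrt n+L$. Restricting the dynamic program for a concave penalty to $\Oh(w)$ diagonals takes $\Ot(nw)$ time. An alignment that leaves these diagonals costs at least $g(w)$, while deleting both strings costs at most $2g(n)$, so the ratio is $\Oh(g(n)/g(w))$. For both penalties above, a constant ratio requires $w=\Omega(n)$. Finally, diagonal-transition methods~\cite{LV88,MMME21} keep one state for each diagonal and each integer cost, which amounts to $n^{3/2}$ states already for $g(L)=\sqrt L$.

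This raises the question of whether alignment with general gap penalties has a constant-factor approximation in close to linear time. To our knowledge, no such algorithm was known for either of the two penalties above. For the class of all concave penalties, we know of none even in truly subquadratic time.

We answer the question positively. A \emph{gap penalty} is any nondecreasing function $g$ with $g(0)=0$ and $g(L+L')\le g(L)+g(L')$. This includes all nondecreasing concave functions vanishing at zero. Substitutions are charged by a metric $\sigma$ on the alphabet, and $D(X,Y)$ denotes the minimum cost of aligning $X$ with $Y$. Section~\ref{sec:prelim} specifies the model.

\begin{theorem}\label{thm:main}
For every fixed $\epsilon\in(0,1]$, there are a constant $C_\epsilon=2^{2^{\Oh(1/\epsilon)}}$ and a randomized algorithm with the following guarantee. Given strings $X,Y$ of total length $n$, a metric $\sigma$, and a gap penalty $g$, it returns in $\Oh(n^{1+\epsilon})$ time an alignment whose cost is, with high probability, at most $C_\epsilon\cdot D(X,Y)$.
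\end{theorem}

The ratio is independent of $g$, $\sigma$, and the alphabet. We derive the theorem from a statement about all positions of a text.

\begin{theorem}\label{thm:pm}
In the same setting, given a pattern $P$ and a text $T$ of total length $n$, one can compute in $\Oh(n^{1+\epsilon})$ time values $\Delta(q)$ for all $q\in[0\dd |T|-|P|]$ such that
\[
D(P,T[q\dd q+|P|))\;\le\;\Delta(q)\;\le\;C_\epsilon\cdot D(P,T[q\dd q+|P|)).
\]
The lower bounds always hold, and the upper bounds hold simultaneously with high probability.
\end{theorem}

For unit costs, Theorem~\ref{thm:main} gives a short proof of the result of~\cite{AN20} and is weaker than~\cite{Ope26}. We do not obtain a $(1+\epsilon)$-approximation for general penalties.

The proof combines two ingredients. The first is \emph{self-comparison}: once a string has been expressed through fragments of another, comparisons between the two can be read from a table that compares the second string with itself. Kociumaka, Mukherjee, and Saha~\cite{KMS23} use this technique with exactly matching fragments for dynamic edit distance. Cheng, Huang, and Zhang~\cite{CHZ25} use it with approximately matching fragments, called \emph{surrogates}, for the Fr\'echet distance. The second ingredient is our procedure for finding surrogates for $m$ pieces with $m^{1+\epsilon}$ comparisons. It works even though long gaps let many pieces go unmatched at almost no cost per piece.

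\subsection{Related Work}

Weighted edit distance assigns costs to individual characters, so the cost of a gap is additive. For metric weights, $(3+\epsilon)$-approximations~\cite{MTW26,DKK26} and a $3$-approximation~\cite{Gor26} are known in truly subquadratic time. Gorbachev~\cite{Gor26} also shows that dropping either symmetry or the triangle inequality makes approximation conditionally hard. The triangle inequality was first used to save comparisons between fragments in~\cite{BEGHS18,CDGKS18}. For the Fr\'echet distance, surrogates have been applied recursively by Katz~\cite{Kat26}, and Huang, Wang, and Zhang~\cite{HWZ26} obtain a constant ratio in near-linear time.

Our search procedure estimates a value defined by alternating averages and maxima on a tree. Relaxing a monotone alignment to independent choices at the children of each node, and then subsampling the tree, is the idea behind the tree distance of~\cite{AKO10}. The estimator we use is the sparse sampling of Kearns, Mansour, and Ng~\cite{KMN02}. We prove everything we need from these techniques. The only result used without proof is Hoeffding's inequality.

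\section{Preliminaries}\label{sec:prelim}

\paragraph{Notations.}
We write $[i\dd j)=\{i,\dots,j-1\}$ and $[i\dd j]=\{i,\dots,j\}$. Strings are indexed from zero, and $X[i\dd j)$ is the fragment at positions $[i\dd j)$. A \emph{run} of a finite set $Z\subseteq\mathbb Z$ is a maximal interval contained in $Z$. For a gap penalty $g$, we write $\runs{g}{Z}$ for the sum of $g(|I|)$ over the runs $I$ of $Z$. Subadditivity gives $g(|Z|)\le\runs{g}{Z}$. For a vector $\nu$ and a set $R$ of indices, $\nu(R)=\sum_{i\in R}\nu_i$.

\paragraph{Model.}
We use a word RAM with $\Oh(\log n)$-bit words that can draw a uniform integer from a range of polynomial size. The functions $\sigma$ and $g$ are evaluated in constant time. Their values are integers, with $g(1)$ and all values of $\sigma$ bounded by $n^{\Oh(1)}$. Real costs, such as $\sqrt L$, can be rounded up. Rounding up preserves monotonicity, subadditivity, and the triangle inequality, and it loses a factor of at most two if all nonzero costs are at least one.

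An event holds \emph{with high probability} if it fails with probability at most $n^{-c}$ for a constant $c$ of our choice. Throughout, $h=\lceil 8/\epsilon\rceil$ is a constant. In time and query bounds, constant factors may depend on $h$, and $\Ot$ hides powers of $\log n$ whose exponents may depend on $h$.

\paragraph{Alignments.}
An \emph{alignment} $\A$ of $X$ onto $Y$ is a set of position pairs $(x,y)$ that is strictly increasing in both coordinates. The positions in a pair are \emph{matched}, and each is the \emph{partner} of the other. Let $U_X$ and $U_Y$ be the sets of unmatched positions. Their runs are the \emph{gaps} of $\A$. We define
\[
\cost(\A)=\sum_{(x,y)\in\A}\sigma(X[x],Y[y])+\runs{g}{U_X}+\runs{g}{U_Y},
\qquad D(X,Y)=\min_{\A}\cost(\A).
\]
The following elementary properties are proved in Appendix~\ref{app:basic}.

\begin{lemma}\label{lem:basic}
For all strings, all fragments of a string $S$, and all finite sets $Z,Z'\subseteq\mathbb Z$:
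\begin{enumerate}[label=(\roman*)]
\item $\runs{g}{Z\cup Z'}\le\runs{g}{Z}+\runs{g}{Z'}$;
\item $g\bigl(\bigl||X|-|Y|\bigr|\bigr)\le D(X,Y)\le g(|X|)+g(|Y|)$;
\item $D(XX',YY')\le D(X,Y)+D(X',Y')$;
\item $D(X,Y)=D(Y,X)$ and $D(X,W)\le D(X,Y)+D(Y,W)$;
\item $D(S[x\dd x'),S[y\dd y'))\le g(|x-y|)+g(|x'-y'|)$.
\end{enumerate}
Each upper bound on $D$ is constructive: given alignments for the terms on its right-hand side, an alignment meeting the bound can be built in linear time.
\end{lemma}

We will place both inputs in one string $S$, extended infinitely in both directions by a fixed character. For $p,q\in\mathbb Z$ and $\ell\ge0$, let
\[
d_\ell(p,q)=D(S[p\dd p+\ell),S[q\dd q+\ell)).
\]
By Lemma~\ref{lem:basic}, $d_\ell$ is symmetric, satisfies the triangle inequality, and obeys
\begin{equation}\label{eq:basic}
d_{\ell+\ell'}(p,q)\le d_\ell(p,q)+d_{\ell'}(p+\ell,q+\ell),\qquad
d_\ell(p,q)\le 2g(\ell),\qquad
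d_\ell(p,q)\le 2g(|p-q|).
\end{equation}

\paragraph{Sampling.}
Hoeffding's inequality states that the average of $s$ independent samples of a $[0,1]$-valued random variable deviates from its mean by more than $\xi$ with probability at most $2e^{-2s\xi^2}$.

\section{Technical Overview}\label{sec:overview}

Recursive algorithms for edit distance cut one string into $m$ pieces and compare each piece with shifted fragments of the other. If the distance is $K$, the shifts are at most $K$ and can be rounded to multiples of $K/m$, which leaves $\Oh(m)$ shifts per piece. Under a general penalty, changing a shift by $r$ costs about $g(r)$. For $g(L)=\sqrt L$, rounding leaves about $m^2$ shifts, and if $g(1)\gg K/m$, no rounding is affordable. We therefore keep every shift. Our subproblem is a \emph{table}, which estimates the distance from one fragment of length $\lambda$ to the fragments starting at $\lambda/2$ consecutive positions.

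\subsection{Step 0: Decomposing an Alignment (Section~\ref{sec:structure})}

Cut the fragment into $m$ \emph{cells} of length $w=\lambda/m$. Up to a constant factor in cost, an alignment can be described by deleting some runs of cells and assigning a shift to each remaining cell. It pays for each deleted run, for each remaining cell at its shift, and for each change of shift. A dynamic program can optimize this description for all starting positions at once.

Done directly, this reduces one table to $\Theta(m^2)$ tables for fragments that are $\Theta(m)$ times shorter, and the recursion takes quadratic time. The next two steps bring the effective number of subproblems close to $m$.

\subsection{Step 1: Searching for Surrogates (Section~\ref{sec:search})}

For each cell, we look for \emph{some} similar fragment in the region of the text under consideration. It need not be the fragment used by an optimal alignment, and the chosen fragments need not appear in order. Abstractly, a matrix contains a cheap monotone path, and we must find entries of comparable total cost, one per row, anywhere in the matrix.

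We keep the best entry found so far in each row. One round of sampling reduces the sum of these entries by almost as much as switching to the hidden path would. Repeating such rounds is not enough, because the sum may be dominated by rows inside long gaps, which have no cheap entry at all. We therefore alternate rounds of sampling with cheap deletions of runs of rows. The deletion costs add up, while the remaining sum drops polynomially, so a constant number of alternations suffices.

\subsection{Step 2: Sharing Self-Comparisons (Section~\ref{sec:recursion})}

By the triangle inequality, the distance from a cell to any fragment in the region can be estimated through the surrogate of that cell. This still requires $\Theta(m^2)$ smaller tables, but almost all of them now compare two \emph{nearby} places of $S$. Over the entire recursion, there are only $\Oh(mn/w)$ such tables at this scale, and we compute each of them once.

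One detail makes this sharing possible. A table exists only for fragments whose start is a multiple of $w$, whereas a cell may match anywhere. We therefore compare windows of length $2w$ and slide the window on the side of the pattern. Among the $w$ windows considered for a cell, one has its counterpart starting at a multiple of $w$.

\section{Decomposing an Alignment}\label{sec:structure}

Let $\A$ be an alignment of $S[p\dd p')$ onto $S[q\dd q')$, with positions indexed as in $S$. We call these fragments the \emph{source} and the \emph{target}. For $x\in[0\dd p'-p]$, let $\phi(x)$ be the partner of the first matched source position that is at least $p+x$. If there is none, let $\phi(x)=q'$. The function $\phi$ is nondecreasing.

For $x\le x'$, the pairs of $\A$ with source position in $[p+x\dd p+x')$ form an alignment $\A[x\dd x')$ of $S[p+x\dd p+x')$ onto $S[\phi(x)\dd\phi(x'))$. Its gaps are parts of distinct gaps of $\A$, so it costs at most $\cost(\A)$.

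\begin{lemma}[Restriction]\label{lem:restrict}
For every $x\in[0\dd p'-p]$, we have $g(|\phi(x)-(q+x)|)\le\cost(\A)$. Moreover, if $0\le x\le x+\ell\le p'-p$, then
\[
d_\ell(p+x,q+x)\le 3\cost(\A).
\]
\end{lemma}
\begin{proof}
The source interval $[p\dd p+x)$ and the target interval $[q\dd\phi(x))$ contain equally many matched positions. Their lengths thus differ by at most the total number of unmatched positions, and $g$ of this number is at most $\cost(\A)$. This proves the first claim.

For the second claim, the distance from $S[p+x\dd p+x+\ell)$ to $S[\phi(x)\dd\phi(x+\ell))$ is at most $\cost(\A)$. By the first claim and Lemma~\ref{lem:basic}(v), the latter fragment is within distance $2\cost(\A)$ of $S[q+x\dd q+x+\ell)$.
\end{proof}

Now let $\lambda=mw$ for integers $m\ge4$ and $w\ge1$. For $i\in[0\dd m)$, \emph{cell} $i$ is the interval $[iw\dd(i+1)w)$, and its \emph{neighborhood} is
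\[
I_i=[a_i\dd a_i')=[(i-1)w\dd(i+2)w)\cap[0\dd\lambda).
\]
Every integer belongs to at most three neighborhoods. We charge runs of cells by the gap penalty $\gamma(r)=g(rw)$.

\begin{lemma}[Decomposition]\label{lem:decomp}
Let $p,q\in\mathbb Z$ and $c=d_\lambda(p,q)$. There are a set $Z\subseteq[0\dd m)$, numbers $e_i\ge0$, and positions $y_i\in[q-\lambda\dd q+\lambda]$, for $i\in[0\dd m)$, such that:
\begin{enumerate}[label=(\alph*)]
\item $d_{2w}(p+x,y_i+x)\le e_i$ whenever $[x\dd x+2w)\subseteq I_i$;
\item the sequence $(y_i+a_i)_i$ is nondecreasing, with values in $[q\dd q+\lambda]$;
\item $\runs{\gamma}{Z}\le c$ and $\sum_{i\notin Z}e_i\le18c$;
\item for all $i_1<\dots<i_r$ outside $Z$, with $r\ge1$,
\[
\sum_{j=1}^{r-1}g(|y_{i_{j+1}}-y_{i_j}|)+g(|q-y_{i_r}|)\le5c.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Fix an optimal alignment $\A$ of $S[p\dd p+\lambda)$ onto $S[q\dd q+\lambda)$. Set
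\[
y_i=\phi(a_i)-a_i,\qquad e_i=3\cost(\A[a_i\dd a_i')),
\]
and let $Z$ consist of those $i$ for which $p+I_i$ contains no matched source position. Property~(b) and the range of $y_i$ follow from the definition of $\phi$. Property~(a) is Lemma~\ref{lem:restrict} applied to $\A[a_i\dd a_i')$, whose source starts at $p+a_i$ and whose target starts at $y_i+a_i$.

For the remaining properties, we first observe how target gaps are counted. Each value of $\phi$ is a matched position or the end of the target. Hence, if a target gap meets $[\phi(x)\dd\phi(x'))$, then it lies entirely in that interval, and the position just before it is matched in $\A[x\dd x')$. In any family of restrictions, a target gap is therefore counted no more often than some matched pair.

We now prove~(c). The cells in a run of $Z$ lie within one source gap. If two cells of $Z$ lie in the same gap, then so do their neighborhoods, and so do the neighborhoods of all cells between them. Distinct runs of $Z$ thus lie in distinct gaps, which gives $\runs{\gamma}{Z}\le c$.

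Next, consider the restrictions $\A[a_i\dd a_i')$ with $i\notin Z$. Each matched pair and each target gap appears in at most three of them. If $p+I_i$ meets a source gap and $i\notin Z$, then $p+I_i$ also contains one of the two positions adjacent to that gap. Each source gap thus contributes at most six parts, none of which costs more than the whole gap. The restrictions cost at most $6c$ in total, so $\sum_{i\notin Z}e_i\le18c$.

Finally, we prove~(d). The source and the target of $\A[a_{i_j}\dd a_{i_{j+1}})$ differ in length by $|y_{i_{j+1}}-y_{i_j}|$. By Lemma~\ref{lem:basic}(ii), the $j$-th summand is at most the cost of this restriction. These restrictions have disjoint sources, so they count each matched pair and each target gap at most once. If $p+a_i$ lies in a source gap and $i\notin Z$, then $p+I_i$ contains the first position after that gap. This happens for at most three indices $i$, so each source gap is cut into at most four parts. The sum is therefore at most $4c$. The last term is at most $c$ by the first claim of Lemma~\ref{lem:restrict}.
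\end{proof}

\section{Searching for Surrogates}\label{sec:search}

This section involves no strings. We are given query access to a matrix $M\in\Zz^{m\times2m}$, with rows and columns indexed from zero, and a gap penalty $\gamma$. We assume that $m\le n$ and that $\gamma(m)$ and all entries of $M$ are at most $n^{\Oh(1)}$. For a function $\tau\colon[0\dd m)\to[0\dd2m)$, define
\[
\val(\tau)=\min_{Z\subseteq[0\dd m)}\Bigl(\runs{\gamma}{Z}+\sum_{i\notin Z}M[i,\tau(i)]\Bigr).
\]
Let $\OPT$ be the minimum of $\val(\pi)$ over all \emph{nondecreasing} functions $\pi$.

\begin{proposition}[\textsc{Search}]\label{prp:search}
Let $\kappa=8h^2+10$. Using $\Ot(m^{1+4/h})$ queries and $\Ot(m^2)$ additional time, one can find a function $\tau$, not necessarily monotone, such that $\val(\tau)\le\kappa\cdot\OPT$ with high probability.
\end{proposition}

\paragraph{Fixing the Parameters.}
We set
\[
B=\lceil(2m)^{1/h}\rceil,\qquad \rho=8\lceil m^{1/h^2}\rceil,\qquad
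\xi=\frac1{4h(h+1)\rho},\qquad s=\Theta(\xi^{-2}\log n),
\]
with a sufficiently large constant in $s$. Note that $2m\le B^h=\Oh(m)$ and $s=\Ot(\rho^2)$.

\subsection{One Round of Sampling}

\begin{lemma}[\textsc{Round}]\label{lem:round}
Let $R\subseteq[0\dd m)$, and let $\nu\in\Zz^m$ have entries at most $n^{\Oh(1)}$. With $\Ot(mB\rho^{2h+1})$ queries and time, one can compute a vector $\nu'\le\nu$ in which each $\nu_i'$ equals $\nu_i$ or a queried entry of row $i$. With high probability, every nondecreasing $\pi$ satisfies
\[
\nu(R)-\nu'(R)\;\ge\;\sum_{i\in R}\max\bigl(\nu_i-M[i,\pi(i)],\,0\bigr)-\frac{\nu(R)}{\rho}.
\]
\end{lemma}

\paragraph{Algorithm.}
If $\nu(R)=0$, we return $\nu$. Otherwise, list the pairs $(i,z)$ with $i\in R$ and $z\in[0\dd\nu_i)$ in lexicographic order, repeating each pair $B^h$ times. We call the items of this list \emph{tokens}. The list is implicit: a token is retrieved from its index by binary search in the prefix sums of $\nu$ over $R$. A column $j$ \emph{covers} a token $(i,z)$ if $M[i,j]\le z$. It thus covers exactly $B^h\max(\nu_i-M[i,j],0)$ tokens of row~$i$.

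Consider a complete $B$-ary tree of depth $h$ whose nodes at depth $t$ split the list into $B^t$ consecutive parts of equal size. Let $\omega_t=2h\rho B^{h-t}$. A \emph{band} of depth $t$ is an interval $[a\omega_t\dd(a+2)\omega_t)$ with $a\in\Zz$; its elements beyond the last column cover nothing. A band of depth $t<h$ contains $2B-1$ bands of depth $t+1$, which we call its \emph{subbands}. The band $J_{\mathrm{root}}=[0\dd2\omega_0)$ contains all columns.

For a node $v$ and a band $J$ of the same depth, we define $V(v,J)\in[0,1]$. If $v$ is a leaf, $V(v,J)$ is the fraction of its tokens covered by some column in $J$. Otherwise,
\begin{equation}\label{eq:V}
V(v,J)=\frac1B\sum_{\text{children }u\text{ of }v}\ \max_{\text{subbands }J'\text{ of }J}V(u,J').
\end{equation}
Algorithm~\ref{alg:round} estimates these values by sampling and uses the estimates to assign a band to each node.

\begin{algorithm}[ht]
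\caption{One round of sampling}\label{alg:round}
\begin{algorithmic}[1]
\Procedure{Estimate}{$v,J$}
  \If{$v$ is a leaf}
    \State Draw $s$ tokens of $v$ independently and uniformly
    \State \Return the fraction of them covered by some column in $J$
  \EndIf
  \State Draw $s$ children $u_1,\dots,u_s$ of $v$ independently and uniformly
  \State \Return $\frac1s\sum_{a=1}^s\max_{J'}\textsc{Estimate}(u_a,J')$, where $J'$ ranges over the subbands of $J$
\EndProcedure
\Procedure{Round}{$R,\nu$}
  \For{each non-root node $u$, in top-down order, with parent $v$}
    \State $J_u\gets$ the subband $J'$ of $J_v$ that maximizes $\textsc{Estimate}(u,J')$\label{ln:choose}
  \EndFor
  \State $\nu'\gets\nu$
  \For{each leaf $v$, each row $i$ with a token in $v$, and each column $j\in J_v$}\label{ln:scan}
    \State $\nu_i'\gets\min(\nu_i',M[i,j])$
  \EndFor
  \State \Return $\nu'$
\EndProcedure
\end{algorithmic}
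\end{algorithm}

\paragraph{Analysis.}
We first compare the value at the root with a monotone path.

\begin{lemma}\label{lem:relax}
Let $\pi$ be nondecreasing, and let $f$ be the fraction of tokens $(i,z)$ covered by column $\pi(i)$. Then $V(\mathrm{root},J_{\mathrm{root}})\ge f-\frac1{2\rho}$.
\end{lemma}
\begin{proof}
The \emph{span} of a node is $[\pi(i)\dd\pi(i')]$, where $i$ and $i'$ are the rows of its first and last token. Call a node of depth $t\ge1$ \emph{steep} if $\pi(i')-\pi(i)>\omega_t$. Since $\pi$ is nondecreasing, these differences sum to less than $2m\le B^h$ at each depth. Hence at most $B^h/\omega_t=B^t/(2h\rho)$ nodes of depth $t$ are steep. Summing over the $h$ depths, at most a $\frac1{2\rho}$ fraction of the tokens belongs to a steep node.

Suppose that a band $J$ contains the span of a node $v$, and let $u$ be a non-steep child of $v$ at depth~$t$. The span of $u$ lies in $J$ and meets at most two consecutive intervals of the form $[a\omega_t\dd(a+1)\omega_t)$. Some subband of $J$ therefore contains it. Starting from the root, choose such subbands in~\eqref{eq:V} until a steep node or a leaf is reached. These choices count every token that is covered by $\pi$ and belongs to no steep node.
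\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
We begin with the cost. A band of depth $h$ has at most $4h\rho$ columns, so a call to \textsc{Estimate} at depth $t$ makes at most $(2Bs)^{h-t}\cdot s\cdot4h\rho$ queries. Line~\ref{ln:choose} starts at most $2B^{t+1}$ calls at each depth $t\in[1\dd h]$. Together, they make $\Oh(B^{h+1}s^h\rho)=\Ot(mB\rho^{2h+1})$ queries. Rows and leaves both partition the token list into intervals, so Line~\ref{ln:scan} considers at most $m+B^h$ pairs $(v,i)$ and makes $\Oh(m\rho)$ queries. The running time exceeds the query bound by a logarithmic factor.

In each call to \textsc{Estimate} at an internal node, consider the average of the \emph{true} values $\max_{J'}V(u_a,J')$ over the sampled children. By Hoeffding's inequality, it is within $\xi$ of $V(v,J)$ with high probability. The same holds for the sampled fraction at a leaf. There are polynomially many calls and each draws fresh samples, so we may assume that all these events occur. By induction on the height, every call then returns $V(v,J)$ with additive error at most $(h+1)\xi$.

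Consequently, Line~\ref{ln:choose} picks a subband whose true value is within $2(h+1)\xi$ of the best one. By~\eqref{eq:V}, the average of $V(v,J_v)$ over the nodes of one depth decreases by at most $2(h+1)\xi$ from each depth to the next. The total decrease is at most $2h(h+1)\xi=\frac1{2\rho}$. By Lemma~\ref{lem:relax}, the average over the leaves is at least $f-\frac1\rho$.

If a token $(i,z)$ of a leaf $v$ is covered by a column in $J_v$, then $\nu_i'\le z$. The tokens with $\nu_i'\le z$ form exactly a $(\nu(R)-\nu'(R))/\nu(R)$ fraction of the list. This fraction is therefore at least $f-\frac1\rho$. The claim follows because $f\cdot\nu(R)=\sum_{i\in R}\max(\nu_i-M[i,\pi(i)],0)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prp:search}}

If $m\le4h^2+5$, we read the whole matrix and return the row minima. We assume from now on that $m>4h^2+5$.

\paragraph{Algorithm.}
We try the guesses $K=2^a/m$ for $a=0,1,\dots$, up to the first one with $K\ge\gamma(m)$. There are $\Oh(\log n)$ guesses, and the last is at least $\OPT$ because all rows can be deleted. For each guess, we start with $R=[0\dd m)$ and $\nu_i=mK$ for all $i$, and we run $2h^2$ \emph{phases}. A phase consists of three steps.
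\begin{enumerate}
\item Record $\Phi=\nu(R)$.
\item Repeat $\nu\gets\textsc{Round}(R,\nu)$ a total of $\rho$ times.
\item Find $Z\subseteq[0\dd m)$ that minimizes
\begin{equation}\label{eq:lagrange}
\frac{\runs{\gamma}{Z}}{K}+\frac{\nu(R\setminus Z)}{K+2\Phi/\rho},
\end{equation}
and set $R\gets R\setminus Z$.
\end{enumerate}
In the end, $\tau(i)$ is the column of the smallest entry queried in row $i$ over all guesses, or column $0$ if that row was never queried.

\paragraph{Running Time.}
Step~3 is an $\Oh(m^2)$-time dynamic program over prefixes of the rows: a transition either keeps one row or deletes an interval. By subadditivity, splitting a run into several deleted intervals never helps. There are $\Ot(\rho)$ rounds in total, and they make
\[
\Ot(mB\rho^{2h+2})=\Ot(m^{1+3/h+2/h^2})\le\Ot(m^{1+4/h})
\]
queries. Since $h\ge8$, the total time is $\Ot(m^2)$.

\paragraph{Correctness.}
Assume that all rounds succeed, and consider the smallest guess $K\ge\OPT$. Fix a nondecreasing $\pi$ and a set $Z^*$ with
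\[
\runs{\gamma}{Z^*}+\sum_{i\notin Z^*}M[i,\pi(i)]\le K.
\]
We claim that, after Step~2 of every phase,
\begin{equation}\label{eq:phase}
\nu(R\setminus Z^*)\le K+2\Phi/\rho.
\end{equation}
Suppose not. Since $\nu$ only decreases, \eqref{eq:phase} also fails before each round of the phase. At each of these moments,
\[
\sum_{i\in R}\max\bigl(\nu_i-M[i,\pi(i)],0\bigr)\ge\nu(R\setminus Z^*)-K>2\Phi/\rho
\qquad\text{and}\qquad \nu(R)\le\Phi.
\]
By Lemma~\ref{lem:round}, each of the $\rho$ rounds decreases $\nu(R)$ by more than $\Phi/\rho$. This is impossible, as $\nu(R)$ starts at $\Phi$ and stays nonnegative.

By~\eqref{eq:phase}, the set $Z^*$ gives~\eqref{eq:lagrange} a value of at most $2$. The set $Z$ chosen in Step~3 therefore satisfies
\[
\runs{\gamma}{Z}\le2K\qquad\text{and}\qquad\nu(R\setminus Z)\le2K+\frac4\rho\,\Phi.
\]
Initially, $\nu(R)=m^2K$. Since $4/\rho\le\min(\frac12,m^{-1/h^2})$, after $2h^2$ phases we have
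\[
\nu(R)\le4K+m^{-2}\cdot m^2K=5K.
\]
As $5K<mK$, each remaining value $\nu_i$ with $i\in R$ is a queried entry, so $M[i,\tau(i)]\le\nu_i$. The complement of $R$ is the union of the $2h^2$ deleted sets. By Lemma~\ref{lem:basic}(i), its penalty is at most $4h^2K$. Hence $\val(\tau)\le(4h^2+5)K$.

If $\OPT\ge1$, then $K<2\,\OPT$, and so $\val(\tau)\le\kappa\cdot\OPT$. If $\OPT=0$, then $K=1/m$, and so the integer $\val(\tau)$ is less than $1$ and equals $0$. \qed

\section{Sharing Self-Comparisons}\label{sec:recursion}

We return to the string $S$. Fix an integer $b\ge2$ with $2b^h\le n$, and let $m=2b$ and $w_k=b^k$ for $k\in[0\dd h]$.

\begin{definition}[Table]\label{def:table}
For $k\in[0\dd h]$ and $u,v\in\mathbb Z$, the \emph{table} $(k,u,v)$ consists of one value $\Delta_k(u,q)$ for each $q\in[vw_k\dd(v+1)w_k)$. We call $k$ its \emph{level}. The table is \emph{sound} if $\Delta_k(u,q)\ge d_{2w_k}(uw_k,q)$ for all these $q$. It is \emph{$\alpha$-accurate} if $\Delta_k(u,q)\le\alpha\cdot d_{2w_k}(uw_k,q)$ for all these $q$. It is \emph{local} if $|u-v|<3m$.
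\end{definition}

Our goal is to compute $\Delta_h(0,q)$ for all $q\in[0\dd n]$. A table is computed when it is first needed and is then kept in a balanced search tree, so no table is computed twice. Tables of level $0$ compare strings of length two, and we compute them exactly in constant time.

\subsection{Algorithm}

Consider a table $(k,u,v)$ with $k\ge1$. Write
\[
w=w_{k-1},\qquad\lambda=mw=2w_k,\qquad p=uw_k,\qquad q_0=vw_k,\qquad Q=[q_0-\lambda\dd q_0+2\lambda).
\]
We use the cells, the neighborhoods $I_i$, and the penalty $\gamma(r)=g(rw)$ of Section~\ref{sec:structure}.

\paragraph{Choosing Surrogates.}
Define $M\in\Zz^{m\times2m}$ by letting rows $0$ and $m-1$ be zero and setting
\begin{equation}\label{eq:M}
M[i,j]=\min_{x\in[(i-1)w\dd iw)}\Delta_{k-1}(vb+j,\;p+x)\qquad\text{for }i\in[1\dd m-1).
\end{equation}
A query to this entry is answered by scanning the table $(k-1,\,vb+j,\,ub+i-1)$.

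We run \textsc{Search} on $M$ and $\gamma$, obtain $\tau$, and set $\mu_i=M[i,\tau(i)]$ for all $i$. For $i\in[1\dd m-1)$, let $u_i=vb+\tau(i)$, and let $x_i$ attain the minimum in~\eqref{eq:M} for $j=\tau(i)$. The two boundary cells use windows of the pattern itself:
\[
(u_0,x_0)=(ub,\,0),\qquad(u_{m-1},x_{m-1})=(ub+m-2,\,(m-2)w).
\]
The \emph{surrogate} of cell $i$ is $S[u_iw\dd u_iw+2w)$. If the tables of level $k-1$ are sound, then every $i\in[0\dd m)$ satisfies
\begin{equation}\label{eq:surrogate}
[iw\dd(i+1)w)\subseteq[x_i\dd x_i+2w)\subseteq I_i
\qquad\text{and}\qquad d_{2w}(p+x_i,\,u_iw)\le\mu_i.
\end{equation}

\paragraph{Comparing through Surrogates.}
For $i\in[0\dd m)$ and $y\in Q$, we compute
\begin{equation}\label{eq:E}
E_i(y)=3\bigl(\mu_i+\Delta_{k-1}(u_i,\,y+x_i)\bigr).
\end{equation}
Since $y+x_i\in[q_0-\lambda\dd q_0+3\lambda)$, this needs only the tables $(k-1,u_i,v')$ with $v'\in[vb-m\dd vb+3m)$. For $i\in[1\dd m-1)$, we have $u_i\in[vb\dd vb+2m)$, so \emph{all these tables are local}. The two boundary cells need at most $8m$ further tables.

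\paragraph{Combining the Cells.}
Let $\hat g(0)=0$ and $\hat g(r)=g(2^{\lceil\log_2r\rceil})$ for $r\ge1$, so that $g\le\hat g\le2g$. We compute values $F_i(y)$ that estimate the distances $d_{iw}(p,y)$ between prefixes. Set $F_0(y)=0$ for $y\in Q$. For $i=1,\dots,m$ and $y\in Q$, set
\begin{align}
F_i'(y)&=\min\Bigl(F_{i-1}(y)+E_{i-1}(y),\ \min_{i'\in[0\dd i)}\bigl(F_{i'}(y)+2\gamma(i-i')\bigr)\Bigr),\label{eq:extend}\\
F_i(y)&=\min_{y'\in Q}\bigl(F_i'(y')+2\hat g(|y-y'|)\bigr).\label{eq:shift}
\end{align}
These recurrences allow three moves: \emph{keeping} a cell, \emph{skipping} a run of cells, and \emph{shifting}. The table consists of the values $\Delta_k(u,q)=F_m(q)$ for $q\in[q_0\dd q_0+w_k)$. Skipping all cells shows that they are at most $2g(\lambda)=n^{\Oh(1)}$, as Proposition~\ref{prp:search} requires at the next level.

\subsection{Correctness}

\begin{lemma}\label{lem:sound}
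Every table is sound, regardless of the random choices. Given a computed table, an alignment of cost at most $\Delta_k(u,q)$ between the corresponding fragments can be recovered in $\Ot(bw_k)$ time.
\end{lemma}
\begin{proof}
We use induction on $k$; level $0$ is exact. By Lemma~\ref{lem:restrict}, the triangle inequality, and~\eqref{eq:surrogate},
\[
d_w(p+iw,y+iw)\le3\,d_{2w}(p+x_i,y+x_i)\le3\bigl(\mu_i+d_{2w}(u_iw,y+x_i)\bigr)\le E_i(y).
\]
It follows by induction on $i$ that $F_i'(y)$ and $F_i(y)$ are at least $d_{iw}(p,y)$. Indeed, the first inequality in~\eqref{eq:basic} justifies keeping a cell, and the first two justify skipping. The third, together with the triangle inequality, justifies shifting. The case $i=m$ gives soundness.

All these inequalities are constructive by Lemma~\ref{lem:basic} and the proof of Lemma~\ref{lem:restrict}. We store the minimizers in~\eqref{eq:extend} and~\eqref{eq:shift} and trace them back. This yields $\Oh(m)$ moves, each taking $\Oh(\lambda)$ time, and it needs at most $2m=4b$ alignments from level $k-1$. The recovery time thus satisfies $t_k\le4b\,t_{k-1}+\Ot(bw_k)$. Since $k\le h$ is bounded by a constant, $t_k=\Ot(bw_k)$.
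\end{proof}

\begin{lemma}\label{lem:accurate}
Let $\alpha\ge1$. Suppose that all tables referenced in~\eqref{eq:M} and~\eqref{eq:E} are $\alpha$-accurate and that \textsc{Search} succeeds. Then the table $(k,u,v)$ is $190\kappa\alpha^2$-accurate.
\end{lemma}
\begin{proof}
Fix $q\in[q_0\dd q_0+w_k)$, let $c=d_\lambda(p,q)$, and take $Z$, $e_i$, and $y_i$ from Lemma~\ref{lem:decomp}. All the positions $y_i$ belong to $Q$.

We first show that $M$ contains a cheap monotone path. Define
\[
\pi(i)=\lceil(y_i+a_i)/w\rceil-vb.
\]
By Lemma~\ref{lem:decomp}(b), the function $\pi$ is nondecreasing, and its values lie in $[0\dd3m/2]\subseteq[0\dd2m)$. For $i\in[1\dd m-1)$, we have $a_i=(i-1)w$, so the offset $x=(vb+\pi(i))w-y_i$ belongs to $[(i-1)w\dd iw)$. In particular, $[x\dd x+2w)\subseteq I_i$. By Lemma~\ref{lem:decomp}(a),
\[
M[i,\pi(i)]\le\Delta_{k-1}(vb+\pi(i),\,p+x)\le\alpha\,d_{2w}(y_i+x,\,p+x)\le\alpha e_i.
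\]
The same bound is trivial in the two zero rows. Lemma~\ref{lem:decomp}(c) now gives $\OPT\le c+18\alpha c\le19\alpha c$. Since \textsc{Search} succeeds, there is a set $Z'$ with
\begin{equation}\label{eq:Zprime}
\runs{\gamma}{Z'}+\sum_{i\notin Z'}\mu_i\le19\kappa\alpha c.
\end{equation}

Next, we bound the cost of keeping cell $i$ at position $y_i$. By~\eqref{eq:surrogate} and Lemma~\ref{lem:decomp}(a), we have $d_{2w}(u_iw,y_i+x_i)\le\mu_i+e_i$. Therefore
\begin{equation}\label{eq:Ebound}
E_i(y_i)\le3\mu_i+3\alpha(\mu_i+e_i)\le6\alpha\mu_i+3\alpha e_i.
\end{equation}

Let $i_1<\dots<i_r$ be the cells outside $Z\cup Z'$. Consider the sequence of moves that starts at position $y_{i_1}$, skips each run of $Z\cup Z'$, and keeps each cell $i_j$ at position $y_{i_j}$. After keeping cell $i_j$, it shifts to $y_{i_{j+1}}$, or to $q$ if $j=r$. If $r=0$, it starts at $q$ and skips all cells. By Lemma~\ref{lem:decomp}(d) and $\hat g\le2g$, the shifts cost at most $20c$. Using Lemma~\ref{lem:basic}(i), Lemma~\ref{lem:decomp}(c), \eqref{eq:Zprime}, and~\eqref{eq:Ebound}, we obtain
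\begin{align*}
F_m(q)&\le2\runs{\gamma}{Z}+2\runs{\gamma}{Z'}+6\alpha\sum_{i\notin Z'}\mu_i+3\alpha\sum_{i\notin Z}e_i+20c\\
&\le2c+6\alpha\cdot19\kappa\alpha c+54\alpha c+20c\;\le\;190\kappa\alpha^2c.\qedhere
\end{align*}
\end{proof}

Call a table $(k,u,v)$ \emph{admissible} if $|uw_k|$ and $|vw_k|$ are at most $(1+3(h-k))n$. The tables of level $h$ that we want are admissible. If $(k-1,u',v')$ is referenced in~\eqref{eq:M} or~\eqref{eq:E}, then each of $u'w$ and $v'w$ is within $3\lambda\le3n$ of $p$ or of $q_0$. Admissible tables thus reference only admissible tables.

\begin{lemma}\label{lem:whp}
Let $\alpha_k=(190\kappa)^{2^k-1}$. With high probability, for every $k\in[0\dd h]$, all admissible tables of level $k$ are $\alpha_k$-accurate.
\end{lemma}
\begin{proof}
For the analysis, give every table its own independent random bits. This defines the contents of all tables, including those that are never requested. The contents of level $k-1$ depend only on the bits of levels below $k$. Once those bits are fixed, each table of level $k$ runs \textsc{Search} on a fixed matrix with fresh randomness, so Proposition~\ref{prp:search} applies. There are $\Oh(n^2)$ admissible tables, and thus all their searches succeed with high probability. The claim follows from Lemma~\ref{lem:accurate} by induction, since $\alpha_0=1$ and $\alpha_k=190\kappa\alpha_{k-1}^2$.
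\end{proof}

\subsection{Running Time}

\begin{lemma}\label{lem:time}
Computing $\Delta_h(0,q)$ for all $q\in[0\dd n]$ takes $\Ot(nb^7)$ time in the worst case.
\end{lemma}
\begin{proof}
We first bound the work for one table of level $k$, excluding recursive calls. \textsc{Search} takes $\Ot(m^2w)$ time, as each query scans $w$ values. Evaluating~\eqref{eq:E} and~\eqref{eq:extend} takes $\Ot(m^2\lambda)$ time. Because $g$ is nondecreasing, \eqref{eq:shift} can be written as
\[
F_i(y)=\min\Bigl(F_i'(y),\ \min_{0\le a\le\lceil\log_2(3\lambda)\rceil}\Bigl(2g(2^a)+\min_{y'\in Q,\ |y'-y|\le2^a}F_i'(y')\Bigr)\Bigr).
\]
For fixed $i$ and $a$, the innermost minima are sliding-window minima and take $\Oh(\lambda)$ time over all $y$. One table therefore costs $\Ot(b^2w_k)$ time.

Let $N_k$ be the number of distinct tables computed at level $k$. We have $N_hw_h=\Oh(n)$. A table of level $k$ requests $\Ot(b^{1+4/h})$ tables to choose its surrogates and to handle its boundary cells. All its other requests are local. Level $k-1$ has only $\Oh(bn/w_{k-1})$ admissible local tables altogether. Hence
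\[
N_{k-1}w_{k-1}\le\Ot(b^{4/h})\cdot N_kw_k+\Oh(bn).
\]
Unrolling this recurrence at most $h$ times gives $N_kw_k=\Ot(nb^5)$ for every $k$. The total time is $\sum_kN_k\cdot\Ot(b^2w_k)=\Ot(nb^7)$.
\end{proof}

\subsection{The Full Algorithm}

It remains to handle arbitrary lengths.

\begin{proof}[Proof of Theorem~\ref{thm:pm}]
If $|P|<2^{h+1}$, we compute each distance exactly in constant time. Otherwise, let $b=\lfloor(|P|/2)^{1/h}\rfloor\ge2$ and $\lambda=2b^h$. Then $\lambda\le|P|<2(b+1)^h\le2^h\lambda$. Cut $P$ into at most $2^h$ consecutive pieces of length at most $\lambda$. For the $j$-th piece, choose a fragment $P_j=P[z_j\dd z_j+\lambda)$ that contains it. Define
\[
c(q)=D(P,T[q\dd q+|P|)),\qquad c_j(q)=D(P_j,T[q+z_j\dd q+z_j+\lambda)).
\]
Applying Lemma~\ref{lem:restrict} to each piece within $P_j$, and then to each $P_j$ within $P$, gives
\[
c(q)\le3\sum_jc_j(q)\le9\cdot2^h\cdot c(q),
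\]
where the first inequality also uses Lemma~\ref{lem:basic}(iii).

For each $j$, we compute the tables for $S=P_jT$ and estimate $c_j(q)$ by $\Delta_h(0,\lambda+q+z_j)$. We return three times the sum of these estimates as $\Delta(q)$. By Lemma~\ref{lem:sound}, we always have $\Delta(q)\ge c(q)$. By Lemma~\ref{lem:whp}, with high probability $\Delta(q)\le\beta\cdot c(q)$ for all $q$, where $\beta=9\cdot2^h\alpha_h$. We set $C_\epsilon=2\beta+1=2^{2^{\Oh(1/\epsilon)}}$. By Lemma~\ref{lem:time} and $h\ge8/\epsilon$, the running time is $\Ot(n^{1+7/h})\le\Oh(n^{1+\epsilon})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By symmetry, assume that $|X|\le|Y|$, and let $Y'=Y[0\dd|X|)$. Lemma~\ref{lem:basic} gives
\[
D(Y,Y')\le g(|Y|-|X|)\le D(X,Y),\qquad\text{and thus}\qquad D(X,Y')\le2D(X,Y).
\]
Run the algorithm above with $P=X$ and $T=Y'$. Recover the alignments of the fragments $P_j$ by Lemma~\ref{lem:sound}, restrict them to the pieces by Lemma~\ref{lem:restrict}, and concatenate the results. In $\Ot(nb)$ time, this yields an alignment of $X$ onto $Y'$ of cost at most $\Delta(0)$. (If $X$ has constant length, we find an optimal one directly.) As an alignment of $X$ onto $Y$, it costs at most
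\[
\Delta(0)+g(|Y|-|X|)\le(2\beta+1)\cdot D(X,Y)=C_\epsilon\cdot D(X,Y)
\]
with high probability.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:basic}}\label{app:basic}

\begin{proof}
(i) Each run of $Z\cup Z'$ is a union of runs of $Z$ and $Z'$, so its length is at most the sum of their lengths. Every run of $Z$ or $Z'$ is used once. The claim follows from monotonicity and subadditivity.

(ii) Every alignment leaves at least $\bigl||X|-|Y|\bigr|$ positions of the longer string unmatched. The empty alignment costs $g(|X|)+g(|Y|)$.

(iii) Concatenate the two alignments and apply~(i).

(iv) Symmetry is immediate. Let $\A$ align $X$ onto $Y$, and let $\A'$ align $Y$ onto $W$. Their composition matches $x$ with $z$ whenever $(x,y)\in\A$ and $(y,z)\in\A'$ for some $y$. By the triangle inequality for $\sigma$, its substitution cost is at most the sum of the substitution costs of $\A$ and $\A'$.

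For a gap $G$ of $\A'$ in $Y$, let $G^{-}$ be the set of positions of $X$ that $\A$ matches into $G$. Then $|G^{-}|\le|G|$. The positions of $X$ left unmatched by the composition are partitioned into the gaps of $\A$ in $X$ and the sets $G^{-}$. A position between two elements of $G^{-}$ is either unmatched by $\A$ or itself in $G^{-}$. Every part of this partition therefore lies within a single gap of the composition. By subadditivity and monotonicity, the gaps of the composition in $X$ cost no more than the gaps of $\A$ in $X$ together with the gaps of $\A'$ in $Y$. Symmetrically, its gaps in $W$ cost no more than the gaps of $\A'$ in $W$ together with the gaps of $\A$ in $Y$. The composition thus costs at most $\cost(\A)+\cost(\A')$.

(v) Adding or removing a prefix or a suffix of length $r$ costs at most $g(r)$. Extend $S[x\dd x')$ to $S[\min(x,y)\dd\max(x',y'))$, and then shrink it to $S[y\dd y')$. Each endpoint moves at most once, by $|x-y|$ and $|x'-y'|$, respectively. The claim follows from~(iv).

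Concatenating and composing alignments takes linear time, so all the constructions above do as well.
\end{proof}

\end{document}
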